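\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bt}[1]{\blacktriangle(#1)}
\DeclareMathOperator{\Isom}{Isom}

\title{CAT(0) Groups Satisfy a Product Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

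\begin{document}
\maketitle

\begin{abstract}
A product theorem describes, with polynomial bounds, the finite subsets of a group that grow slowly under multiplication. Such theorems are known for linear groups and for several classes of groups with hyperbolic features.

We prove one for every group acting properly and cocompactly on a CAT(0) space: if $|A^3|\le K|A|$ and $K\ge2$, then $A$ is covered by $K^C$ cosets of an abelian subgroup commensurated by $\langle A\rangle$, where $C$ depends only on the group. In particular, every finite generating set of the fundamental group of a closed non-positively curved manifold without local Euclidean factor satisfies $|A^3|\ge c|A|^{1+c}$. The proof replaces the median of a tree by a point lying near a definite proportion of the simplices spanned by a finite set.
\end{abstract}

\section{Introduction}

An arithmetic progression $A\subseteq\Z$ satisfies $|A+A+A|\le 3|A|$. In a free group, large sets that grow slowly are confined to cyclic subgroups: by work of Razborov \cite{Razborov} and Safin \cite{Safin}, a finite set not contained in a cyclic subgroup satisfies $|A^3|\ge c|A|^2$. Here $A^n$ is the set of products of $n$ elements of $A$. Slowly growing sets are usually studied through the first of the following notions.

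\begin{definition}
Let $\Gamma$ be a group.
\begin{itemize}
\item A \emph{$K$-approximate subgroup} is a finite symmetric set $A\subseteq\Gamma$, containing the identity, such that $A^2$ is covered by at most $K$ left translates of $A$.
\item An element $h$ \emph{commensurates} a subgroup $Z$ if $Z\cap hZh^{-1}$ has finite index in both $Z$ and $hZh^{-1}$.
\end{itemize}
\end{definition}

Breuillard, Green and Tao \cite{BGT2} proved that in any group a $K$-approximate subgroup is covered by $f(K)$ cosets of a finite-by-nilpotent subgroup. Their proof gives no bound on $f$, and by an example of Eberhard \cite{Eberhard} no polynomial bound holds for all groups. A polynomial bound for a particular group is called a \emph{product theorem}. It is what one needs in order to get growth of the form $|A^3|\ge|A|^{1+c}$.

The known product theorems have two main sources. One is linearity, as in the work of Helfgott \cite{Helfgott}, Breuillard, Green and Tao \cite{BGT1}, and Pyber and Szab\'o \cite{PS}. The other is tree-like geometry, as in the work of Delzant and Steenbock \cite{DS} on hyperbolic groups and of Kerr \cite{Kerr} on mapping class groups and right-angled Artin groups.

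Neither source covers CAT(0) groups. Already lattices in two-dimensional affine buildings can be non-linear \cite{BCL}. Moreover, the basic feature of a tree, that the three sides of a triangle have a common point, has no coarse analogue in irreducible affine buildings of higher rank, by a theorem of Haettel \cite{Haettel}.

Bader and Lazarovich \cite{BL} found a substitute in dimension two. They showed that in a CAT(0) polygonal complex the four full triangles spanned by four points meet in a point or a segment, and they asked about versions in higher dimensions and in coarse geometry. Islam and Rago \cite{IR} have since constructed coarse higher medians in several families of symmetric spaces. We show that a counting version of the median property holds in every cocompact CAT(0) space, and that it is strong enough to give a product theorem.

Our main result is the following.

\begin{theoremA}\label{thm:main}
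Let $\Gamma$ act properly and cocompactly by isometries on a CAT(0) space. There is $C>0$ with the following property. If $K\ge2$ and $A\subseteq\Gamma$ is a finite non-empty set with $|A^3|\le K|A|$, then there is an abelian subgroup $Z\le\langle A\rangle$, commensurated by $\langle A\rangle$, such that $A$ is covered by at most $K^C$ left cosets of $Z$.
\end{theoremA}

Balls in a free group show that a power of $K$ is needed. The word ``commensurated'' cannot be replaced by ``normal''. Indeed, Leary and Minasyan \cite{LM} constructed a CAT(0) HNN extension of $\Z^2$ whose stable letter acts as an irrational rotation. It has no non-trivial normal abelian subgroup, but it is generated by the stable letter and a large box in $\Z^2$, and these sets have bounded tripling.

\begin{corollaryA}\label{cor:growth}
For $\Gamma$ as above there is $c>0$ with the following property. Let $A\subseteq\Gamma$ be finite, and assume that $\langle A\rangle$ is infinite and has no infinite commensurated abelian subgroup. Then
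\[
|A^3|\ge c|A|^{1+c},
\]
and if $1\in A$ then $|A^n|\ge|A|^{cn^c}$ for all $n\ge1$.

The assumption holds for every finite generating set of $\Gamma$ when the space is geodesically complete, is not a point, and has no Euclidean factor.
\end{corollaryA}

To our knowledge, both statements are new already for fundamental groups of closed non-positively curved manifolds and for lattices in exotic affine buildings. The constants come from a compactness argument and we do not compute them. We also do not prove uniform exponential growth, which would require $n$ in place of $n^c$.

We now describe the geometric input. In a tree, every finite family of points has a median, and it lies on at least half of the segments that the family spans. In general we use the barycentric simplex $\bt{x_1,\dots,x_k}$ of Kleiner \cite{Kleiner}, recalled in Definition~\ref{def:simplex}.

\begin{theoremA}\label{thm:selection}
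Let $X$ be a proper CAT(0) space with cocompact isometry group. There are $k\ge2$ and $c_0>0$ such that for every finite non-empty family $(x_i)_{i\in I}$ of points of $X$ there is $y\in X$ with
\[
d\big(y,\bt{x_{i_1},\dots,x_{i_k}}\big)\le1
\]
for at least $c_0|I|^k$ of the tuples $(i_1,\dots,i_k)\in I^k$.
\end{theoremA}

In Euclidean space this is the selection lemma of Boros and F\"uredi \cite{BF} and B\'ar\'any \cite{Barany}. The general case is a short deduction from Gromov's topological overlap theorem \cite{Gromov}. The main work lies in using it.

The idea is as follows. By Theorem~\ref{thm:selection}, a large part of an approximate subgroup moves some point $y$ within a single simplex. An isometry that almost fixes the vertices of this simplex almost fixes all of it, so many of its conjugates almost fix $y$. This produces an approximate subgroup that is almost normal and much smaller than the original one. Iterating, we find elements with few conjugates, and the Flat Torus Theorem turns them into an abelian subgroup.

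Three of our tools come from the study of linear groups. Counting conjugates to find large centralizers goes back to Helfgott \cite{Helfgott}. The dimension in \S\ref{sec:centralizers} is Hrushovski's coarse pseudofinite dimension \cite{Hrushovski}. The shortest vector argument in Lemma~\ref{lem:shortest} is adapted from Breuillard and Green \cite{BG}. We do not use the structure theorem of \cite{BGT2}.

\medskip
The paper is organized as follows.

\S\ref{sec:cat0} and \S\ref{sec:approx} collect facts about abelian subgroups of CAT(0) groups and about approximate subgroups.

In \S\ref{sec:simplices} we prove Theorem~\ref{thm:selection} and apply it to orbits.

In \S\ref{sec:large} we pass to an ultrapower and reduce the problem to finding elements with large centralizers.

In \S\ref{sec:centralizers} we find such elements, allowing losses of size $|A|^{o(1)}$. This is the heart of the paper.

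In \S\ref{sec:poly} we improve the losses to powers of $K$ and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:growth}.

In \S\ref{sec:future} we list some questions.

\section{CAT(0) groups and their abelian subgroups}\label{sec:cat0}

From now on $\Gamma$ acts properly and cocompactly by isometries on a CAT(0) space $X$, which is therefore proper. Constants may depend on this action. We write $C_H(g)$ for the centralizer of $g$ in $H$.

The following facts are standard, see \cite[I.8.4, II.2.8, II.7.1, II.7.4, II.7.6]{BH}.

\begin{claim}\label{claim:basic}
\leavevmode
\begin{enumerate}
\item For every $R$, the number of $g\in\Gamma$ with $d(gx,x)\le R$ is bounded independently of $x\in X$.
\item There is an integer $\tau$ such that every finite subgroup of $\Gamma$ has order at most $\tau$.
\item There is an integer $\nu$ such that every abelian subgroup of $\Gamma$ is finitely generated of rank at most $\nu$.
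\end{enumerate}
\end{claim}

The next lemma is a well known consequence of the Flat Torus Theorem, compare \cite{HP}.

\begin{lemma}\label{lem:flat}
Let $Z\le\Gamma$ be abelian of rank $\rho\ge1$, and let $H$ be the group of elements of $\Gamma$ that commensurate $Z$. Then $H$ preserves a closed convex subset of $X$ isometric to a product $Y\times\E^\rho$. There is a homomorphism $\phi:H\to\Isom(\E^\rho)$ such that $\phi(Z)$ is a lattice of translations and $Z\cap\ker\phi$ is finite.
\end{lemma}

\begin{proof}
Let $Z_1\le Z$ be free abelian of finite index. By \cite[II.7.1]{BH} it acts as a lattice of translations on a $\rho$-dimensional flat $F$. For $h\in H$, the group $Z_1\cap hZ_1h^{-1}$ acts cocompactly on both $F$ and $hF$, so these flats are parallel.

The union of the flats parallel to $F$ is closed and convex. It splits as $Y\times\E^\rho$, and these flats are its fibres \cite[\S2.3.3]{KL}. The group $H$ permutes the fibres, so it acts by product isometries \cite[I.5.3]{BH}. Let $\phi$ be the action on the second factor.

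Then $\phi$ maps $Z_1$ isomorphically onto a lattice of translations. An isometry of $\E^\rho$ that commutes with such a lattice is a translation. The claims about $Z$ follow.
\end{proof}

\begin{corollary}\label{cor:central}
If $Z$ is a central subgroup of $H\le\Gamma$, then $|Z\cap[H,H]|\le\tau$.
\end{corollary}

\begin{proof}
We may assume that $Z$ is infinite. The group $\phi(H)$ commutes with $\phi(Z)$, so it consists of translations. Hence $[H,H]\le\ker\phi$, and $Z\cap[H,H]$ is finite.
\end{proof}

\begin{lemma}\label{lem:finitecomm}
If $H\le\Gamma$ is finitely generated and $[H,H]$ is finite, then the centre of $H$ has index at most $\tau^{\tau+\nu}$.
\end{lemma}

\begin{proof}
The preimage $T$ of the torsion subgroup of $H/[H,H]$ is finite, and $H/T\cong\Z^\rho$ for some $\rho$. So $H$ has a generating set of size at most $\tau+\rho$. Every element has at most $|[H,H]|\le\tau$ conjugates, so the centre has index at most $\tau^{\tau+\rho}$. The centre is then abelian of rank $\rho$, and so $\rho\le\nu$.
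\end{proof}

\section{Approximate subgroups}\label{sec:approx}

We begin with some elementary counting.

\begin{lemma}\label{lem:count}
Let $B,B'$ be finite non-empty subsets of a group.
\begin{enumerate}
\item $|B|\,|B'|\le|BB'|\cdot|B^{-1}B\cap B'B'^{-1}|$.
\item If the group acts on a set and $|Bv|\le L$ for a point $v$, then at least $|B|/L$ elements of $B^{-1}B$ fix $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), fix $b_0\in B$ and $b_0'\in B'$. If $bb'=b_0b_0'$, then $b_0^{-1}b=b_0'b'^{-1}$ lies in the intersection and determines $(b,b')$.

For (2), at least $|B|/L$ elements $b\in B$ send $v$ to the same point. If $b_0$ is one of them, then all the $b_0^{-1}b$ fix $v$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $A$ be a $K$-approximate subgroup of $\Gamma$, let $H\le\Gamma$ and let $m\ge2$.
\begin{enumerate}
\item $A^m$ is covered by $K^{m-1}$ left translates of $A$, and $A^m\cap H$ is covered by $K^{m-1}$ left translates of $A^2\cap H$. In particular, $A^2\cap H$ is a $K^3$-approximate subgroup.
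\item $A$ meets at most $K^2|A|/|A^2\cap H|$ left cosets of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A^2\subseteq FA$ then $A^m\subseteq F^{m-1}A$. If $h\in fA\cap H$ then $fA\cap H\subseteq h(A^2\cap H)$. This gives (1).

If $a_1,\dots,a_q\in A$ lie in distinct cosets, then the sets $a_i(A^2\cap H)$ are disjoint subsets of $A^3$. This gives (2).
\end{proof}

\begin{theorem}[{Tao \cite[\S3]{Tao}}]\label{thm:tao}
There is an absolute constant $C_0$ such that if $K\ge2$ and $A$ is a finite non-empty subset of a group with $|A^3|\le K|A|$, then $(A\cup A^{-1}\cup\{1\})^3$ is a $K^{C_0}$-approximate subgroup.
\end{theorem}

The following lemma will be the source of the polynomial bound.

\begin{lemma}\label{lem:shortest}
Let $A$ be a $K$-approximate subgroup of $\Gamma$ whose elements commensurate an abelian subgroup $Z$. Assume that $A^2\cap Z$ contains an element of infinite order. Then there is $g\in Z$ of infinite order with
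\[
|A^2\cap C_\Gamma(g)|\ge\frac{|A|}{3^\nu K^3}.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be as in Lemma~\ref{lem:flat}. We identify translations with vectors and write $L_h$ for the linear part of $\phi(h)$. The finite set $\phi(A^2)$ contains a non-zero translation. Let $v$ be a shortest one.

For $a\in A$, the vector $L_av$ is the conjugate of $v$ by $\phi(a)$. So it lies in $\phi(A^4)$ and has length $|v|$. Cover $A^4$ by $K^3$ sets $fA$. Two distinct translations in $\phi(fA)$ differ by a translation in $\phi(A^2)$, so they are at distance at least $|v|$. A sphere of radius $|v|$ in $\E^\rho$ contains at most $3^\rho$ points at mutual distance at least $|v|$.

Hence there are at most $3^\nu K^3$ vectors $L_av$. By Lemma~\ref{lem:count}(2), the set $B=\{b\in A^2: L_bv=v\}$ has at least $|A|/(3^\nu K^3)$ elements.

Each $b\in B$ commensurates $Z$, so $L_b$ has rational entries in a basis of the lattice $\phi(Z)$. The common fixed space of these matrices is therefore rational, and it is non-zero. So it contains $\phi(z)\ne0$ for some $z\in Z$.

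Choose $n\ge1$ with $bz^nb^{-1}\in Z$ for all $b\in B$. Then $bz^nb^{-1}$ and $z^n$ have the same image under $\phi$, so they differ by a torsion element of $Z$. Thus $g=z^{n\cdot\tau!}$ commutes with every element of $B$.
\end{proof}

\section{Simplices in CAT(0) spaces}\label{sec:simplices}

\begin{definition}\label{def:simplex}
Let $x_1,\dots,x_k\in X$. For $t=(t_1,\dots,t_k)$ with $t_i\ge0$ and $\sum t_i=1$, let $\sigma(t)$ be the unique minimum point of $\sum_it_i\,d(\cdot,x_i)^2$. The \emph{simplex} $\bt{x_1,\dots,x_k}$ is the image of $\sigma$.
\end{definition}

For $k=2$ this is the geodesic segment. For $k=3$ it is the image of a disc filling the geodesic triangle, so in a polygonal complex it contains the full triangle of \cite{BL}.

The construction commutes with isometries. The point $\sigma(t)$ is the barycentre of the measure $\sum t_i\delta_{x_i}$, and the barycentre map is $1$-Lipschitz for the $1$-Wasserstein distance \cite[Theorem 6.3]{Sturm}. Therefore
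\begin{equation}\label{eq:lip}
d(\sigma(t),\sigma(t'))\le\|t-t'\|_1\max_{i,j}d(x_i,x_j),
\end{equation}
and for every isometry $g$,
\begin{equation}\label{eq:disp}
d(gp,p)\le\max_id(gx_i,x_i)\qquad\text{for all }p\in\bt{x_1,\dots,x_k}.
\end{equation}

\begin{theorem}[Gromov \cite{Gromov}, see also \cite{Karasev}]\label{thm:gromov}
For every $m\ge1$ there is $c_m>0$ such that the following holds. If $\Delta$ is a simplex with $N\ge m+1$ vertices and $f:\Delta\to\R^m$ is continuous, then some point of $\R^m$ lies in the images of at least $c_m\binom{N}{m+1}$ of the $m$-dimensional faces of $\Delta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:selection}]
Cover $X$ by the open balls of radius $1/2$ centred at a maximal $1/2$-separated set. Since $X$ is proper and cocompact, this cover is locally finite and its nerve has finite dimension $n$. A partition of unity gives a continuous map $\psi$ from $X$ to the nerve. Points with the same image lie in a common ball, so the fibres of $\psi$ have diameter at most $1$. Put $m=2n+1$ and $k=m+1$.

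Let $\Delta$ be the simplex with vertex set $I\times\{1,\dots,k\}$. Define $\sigma:\Delta\to X$ as in Definition~\ref{def:simplex}, sending the vertex $(i,j)$ to $x_i$. The image of $\psi\circ\sigma$ lies in a finite complex of dimension at most $n$, and such a complex embeds in $\R^m$.

By Theorem~\ref{thm:gromov}, there is $y\in\sigma(\Delta)$ such that $\psi(y)$ lies in the images of at least $c_m\binom{k|I|}{k}\ge c_m|I|^k$ faces with $k$ vertices. For each such face $F$ we have $d(y,\sigma(F))\le1$. Ordering the vertices of $F$ gives a tuple in $I^k$, and each tuple arises from at most $k^k$ faces. So we may take $c_0=c_mk^{-k}$.
\end{proof}

Theorem~\ref{thm:selection} makes no uniqueness claim. The next example, which is not used later, shows that for these simplices the uniqueness found in \cite{BL} fails in dimension three.

\begin{example}
Let $T$ be a star with centre $o$ and five unit edges with tips $a_1,\dots,a_5$. Let $v_1,\dots,v_5\in\E^2$ be the vertices of a regular pentagon centred at $0$, and put $x_i=(a_i,v_i)\in T\times\E^2$. If all $t_i\le1/2$, then $\sigma(t)=(o,\sum t_iv_i)$.

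The origin is a convex combination of any four of the $v_i$ with weights in $(0,1/2)$, approximately $0.36,0.14,0.14,0.36$. Hence each of the five tetrahedra spanned by four of the $x_i$ contains a neighbourhood of $(o,0)$ in the plane $\{o\}\times\E^2$. On the other hand, each segment $\overline{x_ix_j}$ meets this plane in a single point.
\end{example}

We fix $k$ and $c_0$ as in Theorem~\ref{thm:selection} for the rest of the paper, and apply the theorem to orbits.

\begin{lemma}\label{lem:orbit}
Let $B\subseteq\Gamma$ be finite and non-empty, let $x\in X$, and put $\alpha=c_0(|B|/|B^{-1}B|)^k$. There is $y\in X$ with the following properties.
\begin{enumerate}
\item There are $g_1,\dots,g_k\in B^{-1}B$ such that at least $\alpha|B|$ elements $b\in B$ satisfy
\[
d\big(b^{-1}y,\bt{g_1x,\dots,g_kx}\big)\le1.
\]
\item If $d(bx,x)\le R$ for all $b\in B$, then for every integer $m\ge1$ at least $\alpha|B|/(m+1)^k$ elements $g\in BB^{-1}$ satisfy $d(gy,y)\le4kR/m+2$.
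\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:selection} to the family $(bx)_{b\in B}$. We get a point $y$ within distance $1$ of $\bt{b_1x,\dots,b_kx}$ for at least $c_0|B|^k$ tuples.

For each such tuple and each $b\in B$, the point $b^{-1}y$ is within distance $1$ of $\bt{g_1x,\dots,g_kx}$, where $g_i=b^{-1}b_i$. This gives at least $c_0|B|^{k+1}$ distinct sequences $(b,g_1,\dots,g_k)$. There are at most $|B^{-1}B|^k$ tuples $(g_1,\dots,g_k)$, and (1) follows.

In the situation of (2), the points $g_ix$ are at mutual distance at most $4R$. Sort the parameters $t$ by the values $\lfloor mt_i\rfloor$. By \eqref{eq:lip}, this covers the simplex by at most $(m+1)^k$ sets of diameter at most $4kR/m$.

So there are at least $\alpha|B|/(m+1)^k$ elements $b$ for which the points $b^{-1}y$ are at mutual distance at most $4kR/m+2$. If $b_0$ is one of them, the elements $g=bb_0^{-1}$ are as required.
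\end{proof}

\section{Large subgroups}\label{sec:large}

Fix a non-principal ultrafilter on $\mathbb{N}$, and write $\Gamma^*$, $X^*$ and $\R^*$ for the ultrapowers. An \emph{internal} set or subgroup is an ultraproduct of sets or subgroups. An ultraproduct $B$ of finite sets is called \emph{hyperfinite}, and it has a cardinality $|B|\in\R^*$.

The results of the previous sections apply to internal objects, coordinate by coordinate. For internal subgroups, notions such as generation, rank, order and commensuration are understood coordinatewise. The letters $m$ and $j$ denote ordinary integers, and $\varepsilon$ denotes an ordinary positive real.

We will use \emph{saturation}: a decreasing sequence of non-empty internal sets has non-empty intersection. Equivalently, an internal set covered by an increasing sequence of internal sets lies in one of them.

In this section and the next two, $A\subseteq\Gamma^*$ is an ultraproduct of $K_n$-approximate subgroups of $\Gamma$ with $K_n\ge2$, and $K\in\R^*$ is the class of $(K_n)$.

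\begin{definition}
A \emph{set of losses} for $A$ is a set $\cO$ of positive elements of $\R^*$ that contains $K$, is closed under multiplication, and is closed under passing to smaller positive elements.

Given $\cO$, an internal subgroup $H\le\Gamma^*$ is \emph{large} if $|A|/|A^2\cap H|\in\cO$.
\end{definition}

By Lemma~\ref{lem:approx}(1), we may replace $A^2$ by any $A^m$ with $m\ge2$ in this definition. We will use two sets of losses:
\begin{align*}
\cO_{\mathrm{poly}}&=\{L>0: L\le K^m\text{ for some }m\},\\
\cO_A&=\{L>0:L\le|A|^\varepsilon\text{ for all }\varepsilon\}.
\end{align*}
The second is a set of losses only when $\log K/\log|A|$ is infinitesimal.

\begin{lemma}\label{lem:commensurated}
Let $\cO$ be a set of losses, and let $H_0$ be an internal subgroup normalized by $A$. Assume that there is an internal abelian subgroup $Z\le H_0$ with $|A^2\cap H_0|/|A^2\cap Z|\in\cO$. Then there is such a subgroup that is commensurated by every element of $A$.
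\end{lemma}

\begin{proof}
Choose $Z$ of minimal rank and let $a\in A$. Put $B=A^2\cap Z$ and $B'=aBa^{-1}$. Then $BB'\subseteq A^6\cap H_0$. By Lemmas~\ref{lem:count}(1) and~\ref{lem:approx}(1),
\[
K^3\,|A^2\cap Z\cap aZa^{-1}|\ge|A^4\cap Z\cap aZa^{-1}|\ge\frac{|B|^2}{K^5|A^2\cap H_0|}.
\]
So $Z\cap aZa^{-1}$ also satisfies the assumption. By minimality it has the same rank as $Z$. Hence it has finite index in both $Z$ and $aZa^{-1}$.
\end{proof}

\begin{proposition}\label{prop:chain}
Let $\cO$ be a set of losses, and assume the following.
\begin{itemize}
\item[$(*)$] If $H$ is a large subgroup and $H_0$ is an internal normal subgroup of $H$ with $|A^2\cap H_0|\notin\cO$, then $C_H(g)$ is large for infinitely many $g\in H_0$.
\end{itemize}
Then there is a large abelian subgroup.
\end{proposition}

\begin{proof}
Consider the pairs $(H,Z)$ in which $H$ is large and $Z$ is an internal central subgroup of $H$. One such pair is $(\Gamma^*,1)$. The rank of $Z$ and the order of its torsion subgroup are bounded by $\nu$ and $\tau$. Choose a pair that maximizes the rank and, subject to this, the order of the torsion subgroup.

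We may replace $H$ by the internal subgroup generated by $A^2\cap H$ and $Z$. Let $H_0=[H,H]$ and $F=Z\cap H_0$. By Corollary~\ref{cor:central}, $|F|\le\tau$.

We first show that if $g\in H_0$ and $C_H(g)$ is large, then $g\in F$. The pair $(C_H(g),\langle Z,g\rangle)$ is one of those considered, so $\langle Z,g\rangle$ has the same rank as $Z$. Hence a positive power of $g$ lies in $Z\cap H_0=F$, and $g$ has finite order. By maximality of the torsion subgroup, $g\in Z$, and so $g\in F$.

Since $F$ is finite, $(*)$ gives $|A^2\cap H_0|\in\cO$. Therefore $|A^{12}\cap H_0|\in\cO$ as well.

Let $g$ be a commutator of two elements of $A^2\cap H$. Its conjugates by elements of $A^2\cap H$ lie in $A^{12}\cap H_0$. By Lemma~\ref{lem:count}(2),
\[
|A^4\cap C_H(g)|\ge\frac{|A^2\cap H|}{|A^{12}\cap H_0|}.
\]
So $C_H(g)$ is large, and $g\in F$.

Thus the generators of $H$ commute modulo the central subgroup $F$, and $[H,H]=F$. By Lemma~\ref{lem:finitecomm}, the centre of $H$ has index at most $\tau^{\tau+\nu}$ in $H$. By Lemma~\ref{lem:count}(2), applied to the action on its cosets, the centre is large.
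\end{proof}

\section{Existence of large centralizers}\label{sec:centralizers}

In this section we assume that $\log K/\log|A|$ is infinitesimal, and we prove the following weak form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:weak}
There is an internal abelian subgroup $Z\le\Gamma^*$ with $|A|/|A^2\cap Z|\in\cO_A$.
\end{theorem}

Let $\bG=\bigcup_mA^m$, which is a subgroup of $\Gamma^*$. By saturation, every internal subset of $\bG$ lies in some $A^m$.

\begin{definition}
The \emph{dimension} of a non-empty internal set $B\subseteq\bG$ is the real number $\dim B\in[0,1]$ infinitesimally close to $\log|B|/\log|A|$. The dimension of a subgroup of $\bG$ is the supremum of the dimensions of its internal subsets.

An element $a\in\bG$ \emph{almost normalizes} a subgroup $\bN\le\bG$ if $\dim(\bN\cap a\bN a^{-1})=\dim\bN$.
\end{definition}

\begin{lemma}\label{lem:dim}
Let $\bN\le\bG$ be a subgroup.
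\begin{enumerate}
\item If $\bS,\bT\le\bN$, then $\dim(\bS\cap\bT)\ge\dim\bS+\dim\bT-\dim\bN$.
\item If $a$ almost normalizes $\bN$, then for every subgroup $\bS\le\bG$,
\[
\dim(\bN\cap\bS)=\dim(\bN\cap a\bN a^{-1}\cap\bS)=\dim(a\bN a^{-1}\cap\bS).
\]
\item The elements that almost normalize $\bN$ form a subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma~\ref{lem:count}(1) to internal sets $B\subseteq\bS$ and $B'\subseteq\bT$, and note that $BB'\subseteq\bN$.

The first equality in (2) follows from (1), applied to the subgroups $\bN\cap\bS$ and $\bN\cap a\bN a^{-1}$ of $\bN$. The second follows in the same way inside $a\bN a^{-1}$.

For (3), closure under inverses is clear. If $a$ and $b$ almost normalize $\bN$, apply (2) with $\bS=ab\bN(ab)^{-1}$. This gives $\dim(\bN\cap\bS)=\dim(\bN\cap b\bN b^{-1})=\dim\bN$.
\end{proof}

We will verify $(*)$ for $\cO_A$. Fix $H$ and $H_0$ as in $(*)$. The assumptions say that $\dim(A^2\cap H)=1$ and $\dim(A^2\cap H_0)>0$.

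\begin{definition}
A pair $(U,\bN)$ is \emph{admissible} if
\begin{itemize}
\item $U\subseteq\bG\cap H$ is a symmetric internal set of dimension $1$,
\item $\bN\le\bG\cap H_0$ is a subgroup of positive dimension, which is the union of an increasing sequence of internal sets $N_m$,
\item every element of $U$ almost normalizes $\bN$.
\end{itemize}
\end{definition}

The pair $(A^2\cap H,\bG\cap H_0)$ is admissible. The next proposition is the main step of the paper.

\begin{proposition}\label{prop:step}
Let $\gamma=1/(2k(k+2))$. If $(U,\bN)$ is admissible, then there is an admissible pair $(U',\bN')$ with $\dim\bN'\le(1-\gamma)\dim\bN$.
\end{proposition}

\begin{proof}
Put $\theta=\dim\bN$ and $u=\gamma\theta$, so that $(k+2)u=\theta/2k$.

\medskip
\textbf{Step 1. Choosing a scale.}
Choose an internal set $B\subseteq\bN$ with $\dim B>\theta-u$. Let $r$ be the least positive integer of $\R^*$ for which there is $x\in X^*$ with
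\begin{equation}\label{eq:scale}
\big|\{g\in B^{-1}B: d(gx,x)\le r\}\big|\ge|A|^{\theta-\theta/2k}.
\end{equation}
This is an internal condition on $r$. It holds for large $r$, because $\dim B>\theta-\theta/2k$. The right-hand side of \eqref{eq:scale} is infinite, so $r$ is infinite by Claim~\ref{claim:basic}(1). Fix $x$ as in \eqref{eq:scale}.

For an internal set $P\subseteq X^*$, let
\[
\bS(P)=\{g\in\bG:\text{there is $m$ such that }d(gp,p)\le mr\text{ for all }p\in P\}.
\]
This is a subgroup. We have $\bS(P\cup P')=\bS(P)\cap\bS(P')$, and $\bS(aP)=a\bS(P)a^{-1}$ for $a\in\bG$. Put
\[
f(P)=\dim(\bN\cap\bS(P)).
\]
By Lemma~\ref{lem:dim}(2) and (3),
\begin{equation}\label{eq:inv}
f(aP)=f(P)\qquad\text{for all }a\in U\cup U^2.
\end{equation}
By \eqref{eq:scale},
\begin{equation}\label{eq:lower}
f(\{x\})\ge\theta-\theta/2k.
\end{equation}

We claim that
\begin{equation}\label{eq:upper}
f(\{z\})\le\theta-u\qquad\text{for every }z\in X^*.
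\end{equation}
Otherwise there is an internal set $B_1\subseteq\bN\cap\bS(\{z\})$ with $\dim B_1>\theta-u$. By saturation there is $j$ with $d(bz,z)\le jr$ for all $b\in B_1$. Also $\dim B_1^{-1}B_1\le\theta$.

Apply Lemma~\ref{lem:orbit}(2) to $B_1$ and $z$, with $R=jr$ and $m=16kj$. We get a point $z'$ and an internal set $B_2\subseteq\bN$ such that
\[
\dim B_2>\theta-(k+1)u\qquad\text{and}\qquad d(gz',z')\le r/4+2\ \text{ for all }g\in B_2.
\]
Since $BB_2\subseteq\bN$, Lemma~\ref{lem:count}(1) gives
\[
\dim(B^{-1}B\cap B_2B_2^{-1})>\theta-(k+2)u=\theta-\theta/2k.
\]
The elements of this intersection move $z'$ by at most $r/2+4\le r-1$. This contradicts the minimality of $r$, and proves \eqref{eq:upper}.

\medskip
\textbf{Step 2. Choosing a simplex.}
Apply Lemma~\ref{lem:orbit}(1) to $U$ and $x$. We get $y\in X^*$ and $g_1,\dots,g_k\in U^2$. Let $Y$ be the closed $1$-neighbourhood of $\bt{g_1x,\dots,g_kx}$. Since $U$ is symmetric and $\dim U=\dim U^2=1$, the set of $b\in U$ with $by\in Y$ has dimension $1$.

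By \eqref{eq:inv} and \eqref{eq:lower}, each of the $k$ subgroups $\bN\cap\bS(\{g_ix\})$ has dimension at least $\theta-\theta/2k$. By Lemma~\ref{lem:dim}(1), their intersection has dimension at least $\theta/2$. By \eqref{eq:disp}, this intersection is contained in $\bS(Y)$. Hence
\begin{equation}\label{eq:Y}
f(Y)\ge\theta/2.
\end{equation}

\medskip
\textbf{Step 3. A minimal configuration.}
For a hyperfinite set $P\subseteq X^*$, let
\[
E(P)=\{b\in U: bP\subseteq Y\}.
\]
Call $P$ \emph{good} if $y\in P$ and $\dim E(P)=1$. By Step 2, $\{y\}$ is good. If $P$ is good and $b\in E(P)$, then \eqref{eq:inv}, \eqref{eq:upper} and \eqref{eq:Y} give
\[
\theta/2\le f(Y)\le f(bP)=f(P)\le f(\{y\})\le\theta-u.
\]
Let $\theta'\in[\theta/2,\theta-u]$ be the infimum of $f(P)$ over all good sets.

This infimum is attained. Indeed, for each $j\ge1$ consider the hyperfinite sets $P\ni y$ that satisfy
\[
|E(P)|\ge|A|^{1-1/j}
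\quad\text{and}\quad
\Big|\Big\{g\in N_j:\max_{p\in P}d(gp,p)\le jr\Big\}\Big|\le|A|^{\theta'+1/j}.
\]
They form an internal family. It is non-empty, as it contains every good $P$ with $f(P)<\theta'+1/j$. These families decrease with $j$. By saturation some $P$ lies in all of them, and then $P$ is good and $f(P)=\theta'$.

Fix such a set $P$, write $E=E(P)$, and put
\[
\bN'=\bN\cap\bS(P),\qquad
U'=\Big\{a\in U^2:|E\cap Ea^{-1}|\ge\frac{|E|^2}{2|U^2|}\Big\}.
\]
The subgroup $\bN'$ is an increasing union of internal sets, and its dimension $\theta'$ is positive and at most $(1-\gamma)\theta$.

The set $U'$ is internal and symmetric. The numbers $|E\cap Ea^{-1}|$, for $a\in U^2$, are at most $|E|$ and their sum is $|E|^2$. The terms with $a\notin U'$ contribute at most half of this sum. So $|U'|\ge|E|/2$, and $\dim U'=1$.

Finally, let $a\in U'$. If $b\in E\cap Ea^{-1}$, then $bP\subseteq Y$ and $baP\subseteq Y$. The set $E\cap Ea^{-1}$ has dimension $1$, so $P\cup aP$ is good. By Lemma~\ref{lem:dim}(2) and the definition of $\theta'$,
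\[
\dim(\bN'\cap a\bN'a^{-1})=\dim\big(\bN\cap a\bN a^{-1}\cap\bS(P\cup aP)\big)=f(P\cup aP)\ge\theta'.
\]
So $a$ almost normalizes $\bN'$, and $(U',\bN')$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Let $F\subseteq\Gamma^*$ be a finite set and let $\varepsilon>0$. By iterating Proposition~\ref{prop:step}, we find an admissible pair $(U,\bN)$ with $\dim\bN<\varepsilon/2$.

For every $a\in U$ the subgroup $\bN\cap a^{-1}\bN a$ has positive dimension, so it is infinite. Hence there are $m$ and $g\in N_m\setminus F$ with $aga^{-1}\in N_m$. By saturation, a single $m$ works for all $a\in U$.

It follows that some $g\in N_m\setminus F$ satisfies $aga^{-1}\in N_m$ for at least $|U|/|N_m|$ elements $a\in U$. By Lemma~\ref{lem:count}(2),
\[
|U^2\cap C_H(g)|\ge|U|/|N_m|^2.
\]
By Lemma~\ref{lem:approx}(1), we get $|A^2\cap C_H(g)|\ge|A|^{1-\varepsilon}$.

This holds for every $\varepsilon$. By saturation, there is $g\in H_0\setminus F$ for which it holds for all $\varepsilon$ at once, that is, $C_H(g)$ is large. As $F$ was arbitrary, $(*)$ holds for $\cO_A$. Now apply Proposition~\ref{prop:chain}.
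\end{proof}

\section{Polynomial bounds}\label{sec:poly}

We now drop the assumption on $\log K/\log|A|$. In this section ``large'' refers to $\cO_{\mathrm{poly}}$.

\begin{proposition}\label{prop:poly}
Condition $(*)$ holds for $\cO_{\mathrm{poly}}$.
\end{proposition}

\begin{proof}
Let $H$ and $H_0$ be as in $(*)$. By Lemma~\ref{lem:approx}(1), $A_1=A^2\cap H$ is a $K^3$-approximate subgroup and $B=A_1^2\cap H_0$ is a $K^9$-approximate subgroup. We have $|B|\ge|A^2\cap H_0|>K^m$ for every $m$, so $\log K/\log|B|$ is infinitesimal.

Theorem~\ref{thm:weak}, applied to $B$, gives an internal abelian subgroup $Z$ with $|B|/|B^2\cap Z|\in\cO_B$. We may replace $Z$ by $Z\cap H_0$. Since $|B^2\cap Z|\le K^9|A_1^2\cap Z|$, we have
\[
|A_1^2\cap H_0|/|A_1^2\cap Z|\in\cO_B.
\]
The set $A_1$ normalizes $H_0$, and $\cO_B$ is a set of losses for $A_1$. By Lemma~\ref{lem:commensurated}, we may assume in addition that every element of $A_1$ commensurates $Z$.

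The set $A_1^2\cap Z$ has more than $\tau$ elements, so it contains an element of infinite order. By Lemma~\ref{lem:shortest}, there is $g\in Z\le H_0$ of infinite order with
\[
|A^4\cap C_H(g)|\ge\frac{|A_1|}{3^\nu K^9}.
\]
Since $H$ is large, so is $C_H(g)$. Hence $C_H(g^j)$ is large for every $j\ge1$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:tao}, it is enough to prove the conclusion for $K$-approximate subgroups with $K\ge2$. Suppose that it fails. Then for every $n$ there is a $K_n$-approximate subgroup $A_n$, with $K_n\ge2$, for which it fails with $C=n$. Let $A$ be their ultraproduct.

By Propositions~\ref{prop:poly} and~\ref{prop:chain}, there is a large abelian subgroup $Z$. Let $H_0$ be the internal subgroup generated by $A$. We may replace $Z$ by $Z\cap H_0$. By Lemma~\ref{lem:commensurated}, we may assume that every element of $A$, and hence of $H_0$, commensurates $Z$.

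By Lemma~\ref{lem:approx}(2), $A$ meets at most $K^m$ left cosets of $Z$ for some $m$. So the conclusion holds with $C=m$ for almost all $A_n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Apply Theorem~\ref{thm:main} with $K=\max(2,|A^3|/|A|)$. The subgroup $Z$ is finite, so $|A|\le\tau K^C$. Put $L=2^C\tau$. Since $|A^3|/|A|\ge K/2$, we get
\begin{equation}\label{eq:iterate}
|A^3|/L\ge(|A|/L)^{1+1/C},
\end{equation}
which gives the first inequality.

Assume that $1\in A$. All the sets $A^m$ generate the same subgroup, so \eqref{eq:iterate} applies to each of them. They increase strictly with $m$, because this subgroup is infinite. So for $m=\lceil L^2\rceil$ we have $|A^m|/L\ge|A^m|^{1/2}\ge|A|^{1/2}$. Iterating \eqref{eq:iterate},
\[
|A^{3^jm}|\ge|A|^{(1+1/C)^j/2}\qquad\text{for all }j\ge0.
\]
This gives the second inequality, after decreasing $c$.

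Finally, let $X$ be geodesically complete and not a point, so that $\Gamma$ is infinite. Suppose that $\Gamma$ commensurates an infinite abelian subgroup. By Lemma~\ref{lem:flat}, it preserves a closed convex set $Y\times\E^\rho$ with $\rho\ge1$. The distance to this set is convex, and it is bounded by cocompactness. It is therefore constant on every geodesic line, and so it vanishes. Thus $X=Y\times\E^\rho$ has a Euclidean factor.
\end{proof}

\section{Future directions}\label{sec:future}

\paragraph{Uniform exponential growth.}
Corollary~\ref{cor:growth} gives a lower bound $\exp(c'n^c)$ for the growth, independent of the generating set. Can $n^c$ be replaced by $n$? More strongly, does $|A^n|\ge|A|^{cn}$ hold under the same assumptions? Our argument needs $|A^3|$ to be much closer to $|A|$ than to $|A|^2$, so it does not reach this range.

\paragraph{Other groups.}
The only geometric facts used in Proposition~\ref{prop:step} are Claim~\ref{claim:basic}(1), the covering in the proof of Theorem~\ref{thm:selection}, and the existence of an equivariant barycentre map that is $1$-Lipschitz for the Wasserstein distance. The remaining steps rely on the Flat Torus Theorem. Does Theorem~\ref{thm:main} hold for all groups acting properly and coboundedly on injective metric spaces?

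\paragraph{Medians and rank.}
The number $k$ in Theorem~\ref{thm:selection} comes from a covering at unit scale. If the distance $1$ is replaced by a larger constant, can one take $k$ to be one more than the maximal dimension of a flat? Does the exponent in Theorem~\ref{thm:main} depend only on this dimension, up to a multiplicative constant in the number of cosets?

\end{document}
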